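\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Orr}{\operatorname{Orr}}
\newcommand{\pr}{\phi_{\mathrm{Ray}}}
\newcommand{\pc}{\phi_{\mathrm{cr}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Spectral instability of all nonconstant boundary layer profiles, and the upper branch of the neutral curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
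\maketitle

\begin{abstract}
We prove that every nonconstant $C^4$ shear flow in the half plane which converges exponentially at infinity is spectrally unstable for the Navier--Stokes equations at all large Reynolds numbers $R$. The wall shear may vanish, the flow may reverse, and the critical points may be arbitrarily degenerate. For profiles which carry Tollmien--Schlichting waves, we also compute the growth rate uniformly for wave numbers $R^{-1/4}\ll\alpha\ll1$. When the curvature is negative near the wall and vanishes there to order $m$, this gives the upper branch $\alpha\approx R^{-1/(2m+6)}$ of the neutral curve with its exact constant. The neutral Reynolds number is unique and the crossing is transversal. In particular, we prove the classical $R^{-1/10}$ law for the Blasius profile.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic principle of hydrodynamic stability, which grew out of the work of Heisenberg, Tollmien, Schlichting and Lin, is that a shear layer along a rigid wall cannot remain stable as the viscosity tends to zero; see \cite{DR,Lin}. The first aim of this paper is to prove this principle with no assumption on the shape of the layer. The second is to find where the instability of Tollmien--Schlichting waves ends, for a class of profiles containing that of Blasius.

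Consider the Navier--Stokes equations on $\RR\times\RR_+$, linearized at $u_0=(U(z),0)$:
\begin{equation}\label{NS}
v_t+u_0\cdot\nabla v+v\cdot\nabla u_0+\nabla p=\frac1R\Delta v,\qquad \nabla\cdot v=0,\qquad v_{|z=0}=0 .
\end{equation}
Throughout, $U\in C^4([0,\infty))$ is real and, for some $U_+\in\RR$ and $\eta_0>0$,
\begin{equation}\label{decay}
\sup_{z\ge0}e^{\eta_0z}|\partial_z^k(U(z)-U_+)|<\infty,\qquad 0\le k\le4 .
\end{equation}
For $\alpha>0$, the field $v=\nabla^\perp(\phi(z)e^{i\alpha(y-ct)})$ solves \eqref{NS} with a suitable pressure when $\phi$ solves the Orr--Sommerfeld problem
\begin{equation}\label{OS}
\frac1{i\alpha R}\Delta_\alpha^2\phi=(U-c)\Delta_\alpha\phi-U''\phi,\qquad \phi(0)=\phi'(0)=0,
\end{equation}
where $\Delta_\alpha=\partial_z^2-\alpha^2$. We call $c$ an \emph{eigenvalue} if \eqref{OS} has a nonzero solution in $H^4(\RR_+)$. It is \emph{unstable} if $\Im c>0$, and its growth rate is $\alpha\Im c$. The inviscid counterpart is the Rayleigh problem
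\begin{equation}\label{Ray}
(U-c)\Delta_\alpha\phi-U''\phi=0,\qquad \phi(0)=0,\qquad\phi\in H^2(\RR_+).
\end{equation}

\bigskip
{\bf Which profiles are unstable.} Grenier, Guo and Nguyen \cite{GGN} gave the first mathematical construction of viscous growing modes. Their theorem assumes \eqref{decay} and $U'(0)>0$, and gives a growth rate of order $R^{-1/2}$. The construction uses a single critical layer, close to the wall, and so it also relies on $U(z)\neq U(0)$ for $0<z\le\infty$. Later constructions \cite{BG1,CWZ,LMWZ} likewise require $U'(0)\ne0$ and $U_+\neq U(0)$. This leaves out, for instance, boundary layers at separation and wall jets. Such profiles have inflection points, but an inflection point alone does not imply instability.

\bigskip
{\bf Which wave numbers are unstable.} For inviscidly stable profiles, formal asymptotics \cite{DR,Lin} predict instability between a lower branch $\alpha\approx R^{-1/4}$ and an upper branch, which is
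\begin{itemize}
\item $\alpha\approx R^{-1/6}$ when $U'(0)>0>U''(0)$;
\item $\alpha\approx R^{-1/10}$ for the Blasius profile, which has $U''(0)=U'''(0)=0$.
\end{itemize}
In \cite{GGN} the modes are constructed below the upper branch, and the branch itself is discussed heuristically. Bian and Grenier \cite{BG1} studied the marginal curves of analytic, strictly concave or convex profiles; see \cite{BGI} for the simplicity and crossing properties and their use in bifurcation theory. Chen, Wu and Zhang \cite{CWZ} proved, under \eqref{decay} and $U''(0)<0$, that $\Im c$ changes sign at both scales $R^{-1/4}$ and $R^{-1/6}$. They point out that their method gives growing modes for the Blasius profile, and leave aside the transition at its upper branch. Liu, Ma, Wu and Zhang \cite{LMWZ} showed that $U''(0)>0$ leads to an inviscid instability. For plane Poiseuille flow, Li, Wang and Zhang \cite{LWZ} recently proved uniqueness of both branches and transversal crossing.

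\bigskip
Our first result removes every assumption on the shape of $U$.

\begin{theorem}\label{th-all}
Let $U$ be nonconstant and satisfy \eqref{decay}. There are $R_c,\gamma_0>0$ such that, for every $R\ge R_c$, problem \eqref{OS} has an eigenvalue with
$$\alpha\Im c\ge\gamma_0R^{-1/2}$$
for some $\alpha>0$. More precisely, one of the following holds.
\begin{itemize}
\item[(i)] There is $z_0\ge0$ with $U'(z_0)=0$ and $U(z_0)\ne U_+$. Then \eqref{Ray} has unstable eigenvalues for a sequence of wave numbers tending to zero. Moreover, for all $R\ge R_c$ and all $\alpha$ in an open interval independent of $R$, \eqref{OS} has an eigenvalue with $\alpha\Im c\ge\gamma_0$.
\item[(ii)] There is no such point. Then $U$ is monotone, $U'(0)\neq0$, and Theorem \ref{th-rate} applies after normalization.
\end{itemize}
\end{theorem}

Constant profiles are stable by the energy identity, so the theorem characterizes instability within the class \eqref{decay}. Case (i) contains all non-monotone profiles and all nonconstant profiles with $U'(0)=0$.

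Next, let $U'(0)\ne0$ and $U(z)\neq U(0)$ for $0<z\le\infty$; monotonicity is not needed. Subtracting a constant from $U$ and $c$, and using the symmetry $(U,c,\phi)\mapsto(-U,-\bar c,\bar\phi)$, we arrange that $U(0)=0<U'(0)$. With $L_0=U_+/U'(0)$, the scaling
\begin{equation}\label{scaling}
(U,c,\alpha,R)\mapsto\big(U(L_0\,\cdot)/U_+,\ c/U_+,\ L_0\alpha,\ L_0U_+R\big)
\end{equation}
then reduces us to
\begin{equation}\label{norm}
U(0)=0,\qquad U'(0)=U_+=1,\qquad U>0\ \text{ on }(0,\infty).
\end{equation}
The Tollmien--Schlichting wave speed is close to $\alpha$, and we look for it in
$$\mathbb D_\alpha=\{c:\ |c-\alpha|\le\alpha/2,\ \Im c\ge0\}.$$
Set $M=M(\alpha)=\sup_{[0,3\alpha]}(|U''|+\alpha|U'''|)$ and
$$
\cG=\frac1{\sqrt{2R}}+\pi\alpha^3U''(\alpha),\qquad
\cE=\big(\alpha^{1/6}+(\alpha^4R)^{-1/6}\big)\big(R^{-1/2}+\alpha^3M\big).
$$

\begin{theorem}\label{th-rate}
Assume \eqref{decay} and \eqref{norm}. There are $A_0,\alpha_0,C_0>0$ such that the following holds whenever $A_0R^{-1/4}\le\alpha\le\alpha_0$. Every eigenvalue $c\in\mathbb D_\alpha$ satisfies
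\begin{equation}\label{rate}
|\alpha\Im c-\cG|\le C_0\cE .
\end{equation}
If $\cG>C_0\cE$, there is exactly one eigenvalue in $\mathbb D_\alpha$, and it is unstable and algebraically simple. If $\cG<-C_0\cE$, there is none.
\end{theorem}

For $R^{-1/4}\ll\alpha\ll R^{-1/6}$ this gives $\alpha\Im c=(1+o(1))(2R)^{-1/2}$. The main point, however, is that there is no upper bound on $R$ in terms of $\alpha$, and that the error involves only the curvature near the wall. The formula therefore remains accurate however fast $U''$ vanishes there.

\begin{theorem}\label{th-up}
Assume \eqref{decay}, \eqref{norm} and, for some $\beta>0$ and $m\ge0$,
\begin{equation}\label{order}
U''(z)=-\beta z^m(1+o(1)),\qquad zU'''(z)=\cO(z^m)\qquad\text{as }z\to0 .
\end{equation}
There are $A_1,\alpha_1>0$ and a function $R_{\mathrm{up}}$ on $(0,\alpha_1]$, with
\begin{equation}\label{Rup}
R_{\mathrm{up}}(\alpha)=\frac{1+o(1)}{2\pi^2\beta^2\,\alpha^{2m+6}}\qquad\text{as }\alpha\to0,
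\end{equation}
such that, for $A_1R^{-1/4}\le\alpha\le\alpha_1$, the set $\mathbb D_\alpha$ contains
\begin{itemize}
\item exactly one eigenvalue, simple and unstable, if $R<R_{\mathrm{up}}(\alpha)$;
\item exactly one eigenvalue, simple and real, if $R=R_{\mathrm{up}}(\alpha)$;
\item no eigenvalue if $R>R_{\mathrm{up}}(\alpha)$.
\end{itemize}
The eigenvalue continues analytically in $R$ across $R_{\mathrm{up}}(\alpha)$, where
$$R\,\partial_R(\alpha\Im c)=-\big(\tfrac12+o(1)\big)(2R)^{-1/2}.$$
\end{theorem}

At fixed large $R$, the transition thus occurs at $\alpha=(1+o(1))(2\pi^2\beta^2R)^{-1/(2m+6)}$. If \eqref{order} holds with $\beta<0$, Theorem \ref{th-rate} gives instability in a whole range $A_1R^{-1/4}\le\alpha\le\alpha_1$.

\begin{corollary}\label{cor}
Let $U=f'$ be the Blasius profile, where $2f'''+ff''=0$, $f(0)=f'(0)=0$ and $f'(\infty)=1$. Put $\lambda=f''(0)$. The conclusions of Theorem \ref{th-up} hold after the scaling \eqref{scaling}, and in the original variables
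$$R_{\mathrm{up}}(\alpha)=(1+o(1))\,\frac{8\lambda^{15}}{\pi^2}\,\alpha^{-10}.$$
\end{corollary}

Indeed $U''=-\lambda^2z^2/4+\cO(z^5)$, so that $L_0=1/\lambda$, $m=2$ and $\beta=1/(4\lambda^2)$.

The expression $\cG$ and the resulting constants belong to the classical formal theory \cite{DR,Lin}; our contribution is their proof for degenerate profiles. Theorems \ref{th-rate} and \ref{th-up} concern only the Tollmien--Schlichting region $\mathbb D_\alpha$, and we add nothing to what is known about the lower branch.

Our viscous construction is a version of the Rayleigh--Airy iteration of \cite{GGN}. We treat the Airy part by energy estimates, as in \cite{GMM}, and we shift the wave speed in the Rayleigh part, as in \cite{CWZ}. The required accuracy comes from an explicit critical layer corrector whose main error carries the factor $M$. Transversality follows from analytic continuation, so that we never differentiate the iteration.

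Critical points of $U$ have long been associated with instability. We refer to the formal long wave theory of Drazin and Howard \cite{DH}, to \cite{HR} for separation profiles, to \cite{RR} for free surface flows, and to \cite{GD} for the Prandtl equation. Rayleigh solutions near critical points of finite order are described in \cite{BG2}. In Theorem \ref{th-all} the critical points may be flat and infinitely many may share one level. We therefore replace local expansions by a maximization argument for a positive harmonic function.

\bigskip
\noindent{\bf Notation.} We write $f\lesssim g$ or $f=\cO(g)$ if $|f|\le Cg$ with $C$ depending only on $U$, unless stated otherwise. We write $f\approx g$ if $f\lesssim g\lesssim f$. Powers and logarithms are principal values.

\section{Strategy of proof}

In Sections 2 to 7 we assume \eqref{norm}. Profiles with a critical point are treated independently in Section \ref{sec-crit}.

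\subsection{Operators and parameters}

With
\begin{equation}\label{phys}
\kappa=\frac1{\alpha R},\qquad b=c+i\kappa\alpha^2,\qquad u=U-b,
\end{equation}
the equation in \eqref{OS} reads $\Orr\phi=0$, where
$$\Orr\phi=\cA\Delta_\alpha\phi-U''\phi,\qquad \cA=u+i\kappa\partial_z^2 .$$
Note that $\Im c\ge0$ implies $\Im b>0$. A right inverse of $\Delta_\alpha$ on rapidly decaying functions is
$$\cK f(z)=\int_z^\infty\frac{\sinh\alpha(x-z)}{\alpha}f(x)\,dx .$$

We shall need complex values of $\kappa$. Given $\alpha$ and a real number $\delta>0$, let
$$\Omega=\big\{(b,\kappa)\in\CC^2:\ |b-\alpha|<\tfrac23\alpha,\quad \Im b>-\theta\delta,\quad|\kappa-\delta^3|<\theta\delta^3\big\}.$$
The constant $\theta\in(0,\frac13]$ depends only on $U$ and is fixed in Lemma \ref{lem-airy}. Put
$$\sigma=\frac\delta\alpha,\qquad \ell=\delta\sigma^{1/2}=\alpha\sigma^{3/2},\qquad\tau=\alpha^{1/6}+\sigma^{1/2},\qquad\rho(z)=|u(z)|+\delta .$$
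Here $\delta$ is the thickness of the critical layer and $\ell$ that of the wall sublayer. \emph{We always assume that $\alpha$ and $\sigma$ are sufficiently small, depending only on $U$.}

Fix $z_1\in(0,1]$ with $U'\ge\frac12$ on $[0,z_1]$. For $|b-\alpha|\le\frac34\alpha$ there is a unique $z_c$ with $U(z_c)=\Re b$. The function $U-\Re b$ has the sign of $z-z_c$, and
\begin{equation}\label{u}
|U-\Re b|\approx\min(|z-z_c|,1),\qquad |u(0)|\approx\alpha,\qquad |u|\approx\min(z,1)\ \text{ for }z\ge2\alpha .
\end{equation}

\subsection{Function spaces}

Let $\eta=\eta_0/2$, so that $\alpha<\eta$. We write $\|f\|_\gamma=\|e^{\gamma z}f\|_{L^2(\RR_+)}$ and $\|f\|=\|f\|_0$, and denote the corresponding space by $L^2_\gamma$. The space $X$ is defined by the norm $\|f\|_X=\sup_{z\geq 0} e^{\eta z}|f(z)|$.

\subsection{Behavior at infinity and outline}\label{sec-infty}

As $z\to\infty$, the equation $\Orr\phi=0$ converges to one with constant coefficients and characteristic roots $\pm\alpha$ and $\pm(i(1-b)/\kappa)^{1/2}$. Two of them have negative real part and two have positive real part. By the roughness of exponential dichotomies \cite{Cop}, the solutions in $H^4(\RR_+)$ form a space of dimension two.

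We shall construct a basis $\phi_s,\phi_f$ of this space. Section \ref{sec-ray} treats the Rayleigh equation uniformly as $\Im b\downarrow0$, and Section \ref{sec-airy} provides a right inverse of $\Orr$. In Sections \ref{sec-slow} and \ref{sec-fast} this inverse turns explicit approximate modes into exact ones. The boundary conditions are imposed in Section \ref{sec-disp}.

\section{Rayleigh equation}\label{sec-ray}

In this section $|b-\alpha|\le\frac34\alpha$ and $\Im b>0$. We prove the following.

\begin{proposition}\label{prop-ray}
The equation $u\Delta_\alpha\phi=U''\phi$ has a solution $\pr$ with $\pr-(1-b)e^{-\alpha z}\in X$ and
\begin{align}
\pr(0)&=b_0-b+i\pi\alpha^2U''(\alpha)+\cO\big(\alpha|\log\alpha|(|b-b_0|+M\alpha^2)\big),\label{ray0}\\
\pr'(0)&=1+\cO(\alpha|\log\alpha|).\label{ray1}
\end{align}
Here $b_0=\alpha+\cO(\alpha^2|\log\alpha|)$ is real and independent of $b$. The functions $\psi=\pr/u$ and $P=u^2\psi'$ satisfy
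\begin{equation}\label{P}
|\psi|\lesssim1+\frac\alpha{|u|},\qquad|P|\lesssim\alpha,\qquad|P'|+|P''|\lesssim\alpha^2 .
\end{equation}
\end{proposition}

\subsection{Case $\alpha=0$}

The equation $\phi''=U''\phi/u$ has the solutions $u$ and $v=u\int_{z_1}^zu^{-2}$, with $uv'-u'v=1$. Put $L(z)=1+|\log|u(z)||$.

\begin{lemma}\label{lem-v}
We have $v=-1/U'+\cO(|u|L)$ on $[0,z_1]$, and
$$|v|\lesssim1+z,\qquad|v'|\lesssim L,\qquad|\partial_bv|\lesssim L+z,\qquad|\partial_bv'(0)|\lesssim\alpha^{-1}.$$
\end{lemma}

\begin{proof}
For $z\ge z_1$ the bounds are clear, since $|u|\approx1$. On $[0,z_1]$ let $p=U''/(U')^3$, which is $C^2$. Two integrations by parts give
$$v=-\frac1{U'}-pu\log u+uQ,\qquad Q=\int_{z_1}^zp'\log u\,dx+\Big(\frac1{U'u}+p\log u\Big)(z_1).$$
By \eqref{u}, $\int_0^{z_1}L\lesssim1$. Hence $|Q|\lesssim1$, $|Q'|\lesssim L$ and $|\partial_bQ'|\lesssim1/|u|$. Also
$$\partial_bQ=-\int_{z_1}^z\frac{p'}{U'}(\log u)'\,dx+\cO(1)=\cO(L)$$
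after one more integration by parts. The lemma follows.
\end{proof}

Define
\begin{equation}\label{Gamma}
\Gamma f(z)=u(z)\int_z^\infty vf\,dx-v(z)\int_z^\infty uf\,dx .
\end{equation}
Differentiation gives
\begin{equation}\label{Gid}
\begin{gathered}
(\Gamma f)'=U'\int_z^\infty vf-v'\int_z^\infty uf,\qquad u^2\Big(\frac{\Gamma f}u\Big)'=-\int_z^\infty uf,\\
(\Gamma f)''-\frac{U''}u\Gamma f=f .
\end{gathered}
\end{equation}
The kernel of $\Gamma$ is $u(z)u(x)\int_z^xu^{-2}$ for $x\ge z$. It is $\cO(1+x-z)$, by Lemma \ref{lem-v} if $z\le z_1$ and directly if $z\ge z_1$. Thus $\Gamma$ is bounded on $X$ and on $Y=L^1(e^{\eta z/2}dz)$, uniformly in $b$. The kernel of $\partial_b\Gamma$ is $\cO(L(z)+L(x)+x)$, so $\partial_b\Gamma$ is uniformly bounded from $X$ to $Y$.

\subsection{Case $\alpha\ne0$: proof of Proposition \ref{prop-ray}}

Set
$$g=(1-\alpha^2\Gamma)^{-1}(2\alpha U'e^{-\alpha z}),\qquad\pr=ue^{-\alpha z}+\Gamma g .$$
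Since $(\Delta_\alpha-U''/u)(ue^{-\alpha z})=-2\alpha U'e^{-\alpha z}$, this is a solution. We have $\|g-2\alpha U'e^{-\alpha z}\|_X\lesssim\alpha^3$. From $\partial_bg=\alpha^2(1-\alpha^2\Gamma)^{-1}(\partial_b\Gamma)g$ we get $\|\partial_bg\|_Y\lesssim\alpha^3$. As $\int_0^\infty UU'=\frac12$,
\begin{equation}\label{I}
I(z):=\int_z^\infty ug\,dx=\alpha+\cO(\alpha^2)\qquad\text{for }0\le z\le3\alpha .
\end{equation}
The bounds \eqref{P} follow from $\|\Gamma g\|_X\lesssim\alpha$ and
$$P=-\alpha u^2e^{-\alpha z}-I,\qquad P'=\alpha^2u\pr,\qquad P''=\alpha^2(2U'\pr+P).$$

Now evaluate \eqref{Gamma} and \eqref{Gid} at $z=0$. Lemma \ref{lem-v} and \eqref{I} give \eqref{ray1} and
$$\pr(0)=\alpha-b+\cO(\alpha^2|\log\alpha|),\quad\partial_b\pr(0)=-1+\cO(\alpha|\log\alpha|),\quad\partial_b\pr'(0)=\cO(1).$$
Therefore $N(b)=\pr(0)/\pr'(0)$ satisfies
\begin{equation}\label{N}
N=\alpha-b+\cO(\alpha^2|\log\alpha|),\qquad\partial_bN=-1+\cO(\alpha|\log\alpha|).
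\end{equation}
In particular $N$ has a Lipschitz extension to the closed half disc, and $\Re N$ vanishes at a real point $b_0=\alpha+\cO(\alpha^2|\log\alpha|)$.

To find $\Im N(b_0)$, multiply $\Delta_\alpha\pr=U''\pr/u$ by $\overline{\pr}$, integrate, and take imaginary parts:
$$|\pr'(0)|^2\,\Im N(b)=\int_0^\infty U''|\pr|^2\frac{\Im b}{|U-b|^2}\,dz .$$
Let $b=b_0+iy$ with $y\downarrow0$. The functions $\pr$ are uniformly bounded, and they are equicontinuous near $z_c$ because $|\pr'|\lesssim L$. So the right side equals
$$\pi U''(z_c)|\pr(z_c)|^2/U'(z_c)+o(1).$$
By Lemma \ref{lem-v}, $\pr(z_c)=I(z_c)/U'(z_c)+o(1)$. Moreover $z_c=\alpha+\cO(\alpha^2|\log\alpha|)$, so that $U''(z_c)=U''(\alpha)+\cO(M\alpha|\log\alpha|)$. With \eqref{I} and \eqref{ray1} we obtain
$$N(b_0)=i\pi\alpha^2U''(\alpha)+\cO(M\alpha^3|\log\alpha|).$$
Integrating the second relation in \eqref{N} from $b_0$ to $b$ and multiplying by $\pr'(0)$ gives \eqref{ray0}. \qed

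\section{Airy equation and a right inverse of $\Orr$}\label{sec-airy}

\begin{proposition}\label{prop-S}
For $(b,\kappa)\in\Omega$ there is a bounded operator $\cS:L^2_\eta\to H^4\cap X$, holomorphic in $(b,\kappa)$, such that $\Orr\cS F=F$ and
$$|\cS F(0)|\lesssim(1+\alpha\delta^{-1/2})\|F\|_\eta,\qquad|(\cS F)'(0)|\lesssim\delta^{-1/2}\|F\|_\eta .$$
\end{proposition}

\subsection{The Airy resolvent}

The next estimate is of a standard type; compare \cite{CLWZ}.

\begin{lemma}\label{lem-airy}
If $\theta$ is small enough, then $\cA:H^2\cap H^1_0\to L^2$ is invertible for $(b,\kappa)\in\Omega$, and
$$\|\rho\,\cA^{-1}F\|_\gamma\lesssim\|F\|_\gamma\qquad\text{for }0\le\gamma\le\theta/\delta .$$
\end{lemma}

\begin{proof}
First let $\kappa=\delta^3$, $\Im b\ge0$ and $\cA w=F$. The imaginary part of $\int F\bar w$ gives
\begin{equation}\label{en}
\Im b\,\|w\|^2+\delta^3\|w'\|^2\le\|F\|\|w\| .
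\end{equation}
Let $s(z)$ be $(z-z_c)/\delta$ truncated to $[-1,1]$. The real part of $\int Fs\bar w$ gives
$$\int(U-\Re b)s|w|^2\le\|F\|\|w\|+\delta^2\|w'\|\|w\| .$$
The weight on the left is nonnegative, and is at least a multiple of $\delta$ for $|z-z_c|\ge\delta$. Also $\int_{|z-z_c|\le\delta}|w|^2\le4\delta\|w\|\|w'\|$. Hence $\delta\|w\|\lesssim\|F\|+\delta^2\|w'\|$. By \eqref{en}, $\delta^2\|w'\|\le(\delta\|w\|\|F\|)^{1/2}$, and so
$$(\delta+\Im b)\|w\|+\delta^2\|w'\|\lesssim\|F\|.$$
The real part of $\int F(U-\Re b)\bar w$ now gives $\|(U-\Re b)w\|\lesssim\|F\|$. Using the equation,
\begin{equation}\label{apriori}
\|\rho w\|+\delta^2\|w'\|+\delta^3\|w''\|\lesssim\|F\| .
\end{equation}
The adjoint of $\cA$ is its complex conjugate, which is also injective. So $\cA$ is invertible.

In general, $e^{\gamma z}\cA e^{-\gamma z}$ differs from an operator of the above kind by
$$-i\min(\Im b,0)+i(\kappa-\delta^3)\partial_z^2-2i\kappa\gamma\partial_z+i\kappa\gamma^2 .$$
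By \eqref{apriori} this perturbation has relative norm $\cO(\theta)$, and a Neumann series concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop-S}}

In this proof $v$ and $\Gamma$ are taken at $b+i\delta$, which lies in the range of Section \ref{sec-ray}. Write $u_1=u-i\delta$, so that $|u_1|\approx\rho$. Let $\|F\|_\eta=1$ and define
$$w=\cA^{-1}F,\qquad\phi=(1-\alpha^2\Gamma)^{-1}\Gamma w,\qquad f=w+\alpha^2\phi,\qquad\xi=\phi/u_1 .$$
Then $\phi=\Gamma f$ and $\Delta_\alpha\phi=w+U''\xi$. Hence
\begin{equation}\label{param}
\Orr\phi=F+\mathcal RF,\qquad\mathcal RF:=i\delta U''\xi+i\kappa(U''\xi)'' .
\end{equation}

We have $\|\rho w\|_\eta\lesssim1$ and $\int_0^1\rho^{-2}\lesssim\delta^{-1}$. The Cauchy--Schwarz inequality gives $\|\Gamma w\|_X\lesssim\delta^{-1/2}$, and so $\|\phi\|_X\lesssim\delta^{-1/2}$. With $B=1+\alpha^2\delta^{-1/2}$, it also gives
$$\int_0^\infty(1+x)|f|\lesssim\delta^{-1/2},\qquad\int_0^\infty(1+x)|u_1f|\lesssim B,\qquad\|f\|\lesssim\delta^{-1}.$$
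From \eqref{Gamma} and \eqref{Gid} we deduce
$$|\xi|\lesssim\delta^{-1/2}+\frac B\rho,\qquad|\xi'|\lesssim\frac B{\rho^2},\qquad|\xi''|\lesssim\frac{|f|}\rho+\frac B{\rho^3}.$$
The derivatives of $U$ are $\cO(e^{-2\eta z})$, and $\|e^{-\eta z}\rho^{-j}\|\lesssim\delta^{1/2-j}$ for $j=1,2,3$. Therefore
$$\|\mathcal RF\|_\eta\lesssim B\delta^{1/2}=\delta^{1/2}+\alpha^2 .$$
At the wall, $|u_1(0)|\approx\alpha$ and $|v'(0)|\lesssim|\log\alpha|$, so
$$|\phi(0)|\lesssim\alpha\delta^{-1/2}+B\lesssim1+\alpha\delta^{-1/2},\qquad|\phi'(0)|\lesssim\delta^{-1/2}+B|\log\alpha|\lesssim\delta^{-1/2}.$$
Finally $\phi\in H^4$, because $\phi\in X$ and $\Delta_\alpha\phi\in H^2$. Denote the map $F\mapsto\phi$ by $\cS_0$ and put $\cS=\cS_0(1+\mathcal R)^{-1}$. For fixed $\alpha$ and $\delta$, every operator used is holomorphic in $(b,\kappa)$. \qed

\section{Construction of the slow Orr--Sommerfeld mode}\label{sec-slow}

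A \emph{slow mode} is a solution $\phi\in H^4$ of $\Orr\phi=0$ with $\phi-(1-b)e^{-\alpha z}\in X$. One slow mode, holomorphic on $\Omega$, is
\begin{equation}\label{phis}
\phi_s=(1-b)\big(e^{-\alpha z}+\cS(U''e^{-\alpha z})\big),\qquad|\phi_s(0)|+|\phi_s'(0)|\lesssim\delta^{-1/2}.
\end{equation}
When $\Im b>0$ we construct another one, with much more precise boundary values.

\begin{proposition}\label{prop-slow}
For $(b,\kappa)\in\Omega$ with $\Im b>0$, there is a slow mode $\tilde\phi_s$ such that
$$\tilde\phi_s(0)=\pr(0)+\cO\big(\tau(M\alpha^2+\ell)\big),\qquad\tilde\phi_s'(0)=\pr'(0)+\cO(\alpha).$$
\end{proposition}

\subsection{The singularity in the critical layer}

The classical viscous replacement for $1/\zeta$ is the Scorer-type function
$$W(\zeta)=i\int_0^\infty e^{-it\zeta-\kappa t^3/3}\,dt,\qquad\Im\zeta<0 .$$

\begin{lemma}\label{lem-W}
We have $\zeta W+i\kappa W''=1$ and $|W^{(j)}(\zeta)|\lesssim(|\zeta|+\delta)^{-j-1}$ for $j=0,1,2$. The function $d_0=W-1/\zeta$ has a primitive $d_1$ such that
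\begin{equation}\label{d1}
|u\,d_1(u)|\lesssim\delta,\qquad\int_0^{3\alpha}|d_1(u(z))|\,dz\lesssim\delta .
\end{equation}
\end{lemma}

\begin{proof}
The identity is $\int_0^\infty(i\zeta+\kappa t^2)e^{-it\zeta-\kappa t^3/3}dt=1$. Taking absolute values gives $|W^{(j)}|\lesssim\delta^{-j-1}$. The function $t^je^{-\kappa t^3/3}$ vanishes to order $j$ at zero, and by scaling its derivative of order $j+1$ is $\cO(1)$ in $L^1$. Integrating by parts $j+1$ times gives $|W^{(j)}|\lesssim|\zeta|^{-j-1}$.

Since $d_0=-i\kappa W''/\zeta$, the primitive $d_1(\zeta)=-\int_1^\infty\zeta d_0(t\zeta)\,dt$ satisfies
$$|d_1(\zeta)|\lesssim h(|\zeta|),\qquad h(r)=\int_r^\infty\frac{\delta^3\,ds}{s(s+\delta)^3}.$$
The function $h$ decreases and $\int_0^\infty h=\delta/2$, so also $rh(r)\le\delta/2$. As $|u|\ge|z-z_c|/2$ on $[0,3\alpha]$, this proves \eqref{d1}.
\end{proof}

Let $\chi$ be a cutoff equal to $1$ on $[0,2\alpha]$ and to $0$ on $[3\alpha,\infty)$, with $|\chi^{(j)}|\lesssim\alpha^{-j}$ for $j\le2$. With $\psi$ and $P$ from Proposition \ref{prop-ray}, define
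$$e(z)=\int_z^\infty\chi P\,d_0'(u)\,dx,\qquad\tilde\psi=\psi+e,\qquad\pc=\cK(U''e).$$
Both $e$ and $\pc$ vanish for $z\ge3\alpha$, and
\begin{equation}\label{tpsi}
\tilde\psi'=(1-\chi)\frac P{u^2}-\chi PW'(u),\qquad\Delta_\alpha(\pr+\pc)=U''\tilde\psi .
\end{equation}

\begin{lemma}\label{lem-res}
We have $|\pc|\lesssim M\alpha\delta$ and $|\pc'(0)|\lesssim M\delta$. The error $F=\Orr(\pr+\pc)$ satisfies
\begin{equation}\label{res}
\|F\|_\eta\lesssim M\big(\alpha^{3/2}\sigma+\alpha^{5/2}\sigma^{1/2}\big)+\alpha^{3/2}\sigma^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $g_0=\chi P/U'$ and $g_1=g_0'/U'$, extended by zero beyond $3\alpha$. By \eqref{P}, $|g_0|\lesssim\alpha$, $|g_1|\lesssim1$ and $|g_1'|\lesssim\alpha^{-1}$. Two integrations by parts give
$$e=-g_0d_0(u)+e_1,\qquad e_1=g_1d_1(u)+\int_z^\infty g_1'd_1(u)\,dx .$$
On $[0,3\alpha]$ we have $|u|\lesssim\alpha$ and, by \eqref{d1}, $|e_1|\lesssim|d_1(u)|+\delta/\alpha$. Thus
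$$\|e_1\|_{L^1}+\|ue_1\|_{L^\infty}\lesssim\delta.$$

\medskip\noindent{\bf Estimate of the corrector.} We have $\pc'(z)=-\int_z^\infty\cosh(\alpha(x-z))\,U''e\,dx$. The part containing $e_1$ is $\cO(M\delta)$. The other part is $\int_z^\infty q\,\partial_x[d_1(u)]\,dx$, where
$$q=\cosh(\alpha(x-z))\,U''g_0/U',\qquad|q|\lesssim M\alpha,\qquad|\partial_xq|\lesssim M .$$
Integrating by parts, we get $|\pc'|\lesssim M(\alpha|d_1(u)|+\delta)$ on $[0,3\alpha]$. Both bounds on $\pc$ now follow from \eqref{d1}.

\medskip\noindent{\bf Estimate of the error.} By \eqref{tpsi},
$$F=U''\big(ue+i\kappa\tilde\psi''-\pc\big)+i\kappa\big(2U'''\tilde\psi'+U''''\tilde\psi\big).$$
On $[0,3\alpha]$, Lemma \ref{lem-W} and \eqref{tpsi} give
$$ue=i\kappa g_0W''(u)+\cO(\delta),\qquad\tilde\psi''=-g_0(U')^2W''(u)+\cO(\delta^{-2}).$$
The leading terms nearly cancel, since $1-(U')^2=\cO(\alpha)$ there:
$$|ue+i\kappa\tilde\psi''|\lesssim\delta+\alpha^2\delta^3\rho^{-3}.$$
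Next, $|\tilde\psi'|\lesssim\alpha\rho^{-2}$ and $|\tilde\psi(3\alpha)|\lesssim1$, so $|\tilde\psi|\lesssim\alpha/\delta$. Since $|U''|\le M$ and $|U'''|\le M/\alpha$, we obtain
$$|F|\lesssim M(\delta+\alpha^2\delta^3\rho^{-3})+\alpha\delta^2\qquad\text{on }[0,3\alpha].$$
For $z\ge3\alpha$ we have $F=i\kappa(U''\psi)''$. By \eqref{P} and \eqref{u}, this is bounded by a multiple of $\delta^3e^{-\eta_0z}(1+\alpha\min(z,1)^{-3})$. Altogether
$$\|F\|_\eta\lesssim M(\alpha^{1/2}\delta+\alpha^2\delta^{1/2})+\alpha^{3/2}\delta^2+\alpha^{-3/2}\delta^3 .$$
Substituting $\delta=\alpha\sigma$ gives \eqref{res}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-slow}}

The function $\tilde\phi_s=\pr+\pc-\cS F$ is a slow mode. By Proposition \ref{prop-S} and \eqref{res}, we have $|(\cS F)'(0)|\lesssim\alpha$ and
$$|\cS F(0)|\lesssim(1+\alpha^{1/2}\sigma^{-1/2})\|F\|_\eta\lesssim M\alpha^{3/2}\sigma+M\alpha^2(\sigma^{1/2}+\alpha^{1/2})+\alpha^{1/2}\ell .$$
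Since $M\lesssim1$,
$$M\alpha^{3/2}\sigma\lesssim\alpha^{1/6}(M\alpha^2)^{1/3}\ell^{2/3}\le\alpha^{1/6}(M\alpha^2+\ell).$$
Together with $|\pc(0)|\lesssim M\alpha^2\sigma$ and $|\pc'(0)|\lesssim\alpha$, this proves the proposition. \qed

\section{Construction of the fast Orr--Sommerfeld mode}\label{sec-fast}

Because $\sigma$ is small, the critical layer is separated from the wall and the fast mode is close to an exponential.

\begin{proposition}\label{prop-fast}
There is a solution $\phi_f\in H^4\cap X$ of $\Orr\phi_f=0$, holomorphic on $\Omega$, with $\phi_f'(0)\neq0$ and
$$\frac{\phi_f(0)}{\phi_f'(0)}=-e^{i\pi/4}\Big(\frac\kappa b\Big)^{1/2}\big(1+\cO(\tau)\big).$$
\end{proposition}

\begin{proof}
Let $\mu=e^{-i\pi/4}(b/\kappa)^{1/2}$, so that $i\kappa\mu^2=b$ and $\cA e^{-\mu z}=Ue^{-\mu z}$. On $\Omega$ we have $|\arg b|\le\pi/4$ and $|\arg\kappa|\le\pi/8$. Hence $\Re\mu\approx|\mu|\approx1/\ell$. Take $\gamma=\theta/\delta$, which is less than $\frac12\Re\mu$ for small $\sigma$, and let
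$$w=-\cA^{-1}(Ue^{-\mu z}).$$
Lemma \ref{lem-airy} gives $\|\rho w\|_\gamma\lesssim\ell^{3/2}$. Since $\alpha\lesssim|u|+U\lesssim\rho\,(1+z/\delta)$, it follows that $\|w\|_{\gamma/2}\lesssim\ell^{3/2}/\alpha$. By the Cauchy--Schwarz inequality, $r=(\mu^2-\alpha^2)\cK w$ satisfies
$$|\partial_z^jr|\lesssim\ell^{-2}\delta^{3/2-j}\,\frac{\ell^{3/2}}\alpha\,e^{-\gamma z/2}=\delta^{-j}\sigma^{3/4}e^{-\gamma z/2},\qquad j=0,1 .$$
The function $\phi_{f,0}=e^{-\mu z}+r$ solves $\cA\Delta_\alpha\phi_{f,0}=0$, and $\|\phi_{f,0}\|_\eta\lesssim\delta^{1/2}$. Thus $\phi_f=\phi_{f,0}+\cS(U''\phi_{f,0})$ solves $\Orr\phi_f=0$. Proposition \ref{prop-S} gives
$$\phi_f(0)=1+\cO(\sigma^{3/4}+\delta^{1/2}+\alpha),\qquad\phi_f'(0)=-\mu\big(1+\cO(\sigma^{5/4}+\ell)\big).$$
All these errors are $\cO(\tau)$.
\end{proof}

\section{Study of the dispersion relation}\label{sec-disp}

\subsection{Expansion of the dispersion relation}

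Since $\phi_s\notin X$ and $0\ne\phi_f\in X$, these two functions are independent. By Section \ref{sec-infty} they span the $H^4$ solutions. The solutions whose derivative vanishes at the wall are thus the multiples of
$$\Phi=\phi_s-\frac{\phi_s'(0)}{\phi_f'(0)}\phi_f .$$
The function $\cD(b,\kappa)=\Phi(0)$ is holomorphic on $\Omega$. When $(b,\kappa)\in\Omega$ is given by \eqref{phys}, $c$ is an eigenvalue if and only if $\cD(b,\kappa)=0$, and its eigenspace is spanned by $\Phi$.

A simple zero in $b$ gives an algebraically simple eigenvalue. Indeed, a generalized eigenfunction $\phi_1\in H^4$ would satisfy $\Orr\phi_1=\Delta_\alpha\Phi=\Orr\partial_b\Phi$ and $\phi_1(0)=\phi_1'(0)=0$. Then $\phi_1-\partial_b\Phi$ would be a multiple of $\Phi$, which forces $\partial_b\cD=0$.

\begin{proposition}\label{prop-D}
On $\Omega$ we have $|\cD|\lesssim\delta^{-1/2}$. If in addition $\Im b>0$, then
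\begin{equation}\label{D}
\cD(b,\kappa)=b_0-b+i\pi\alpha^2U''(\alpha)+e^{i\pi/4}\Big(\frac\kappa\alpha\Big)^{1/2}+\cO\big(\tau(|b-b_0|+M\alpha^2+\ell)\big).
\end{equation}
\end{proposition}

\begin{proof}
The first bound follows from \eqref{phis} and Proposition \ref{prop-fast}. The difference $\tilde\phi_s-\phi_s$ is a solution in $H^4\cap X$, hence a multiple of $\phi_f$. So $\Phi$ is unchanged if $\phi_s$ is replaced by $\tilde\phi_s$. Propositions \ref{prop-ray}, \ref{prop-slow} and \ref{prop-fast} now give \eqref{D} with $(\kappa/b)^{1/2}$ in place of $(\kappa/\alpha)^{1/2}$. These two numbers differ by
$$\cO(\ell|b-\alpha|/\alpha)=\cO\big(\sigma^{3/2}|b-b_0|+\ell\alpha|\log\alpha|\big),$$
which is an admissible error.
\end{proof}

\subsection{The growth rate: proof of Theorem \ref{th-rate}}

Take $\delta^3=\kappa=1/(\alpha R)$. Then $\sigma=(\alpha^4R)^{-1/3}\le A_0^{-4/3}$ is small for large $A_0$, and $\alpha\ell=R^{-1/2}$. Put
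$$b_*=b_0+i\pi\alpha^2U''(\alpha)+e^{i\pi/4}\ell,\qquad\Lambda=M\alpha^2+\ell .$$
We have $\alpha\Im b_*=\cG$ and $\alpha\tau\Lambda=\cE$. Also $|b-c|=\alpha^3\ell^2\le\tau\Lambda$. If $c\in\mathbb D_\alpha$, then $(b,\kappa)\in\Omega$ and $\Im b>0$. By \eqref{D}, for $\Im b>0$,
$$|\cD(b,\kappa)-(b_*-b)|\le C_1\tau(|b-b_*|+\Lambda).$$
We may assume $C_1\tau\le\frac12$. Every zero with $\Im b>0$ then satisfies $|b-b_*|\le2C_1\tau\Lambda$. This gives \eqref{rate} with $C_0=3C_1+1$, and hence also the last assertion of the theorem.

Suppose that $\cG>C_0\cE$. Since $|b_*-\alpha|+\Lambda\lesssim\alpha(\alpha|\log\alpha|+\sigma^{3/2})$, every point of the disc $|b-b_*|\le3C_1\tau\Lambda$ corresponds to some $c\in\mathbb D_\alpha$ with $\Im c>0$. By Rouch\'e's theorem, $\cD$ has exactly one zero in this disc, counted with multiplicity. \qed

\subsection{Upper stability branch: proof of Theorem \ref{th-up}}

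Let $R_*=(2\pi^2\beta^2\alpha^{2m+6})^{-1}$ and $k=R_*/R$. Here $o(1)$ refers to $\alpha\to0$ and is uniform in the other variables. By \eqref{order}, $M\lesssim\alpha^m$, and so
$$\cG=(2R_*)^{-1/2}\big(k^{1/2}-1+o(1)\big),\qquad\cE\lesssim\big(\alpha_1^{1/6}+A_1^{-2/3}\big)R_*^{-1/2}(k^{1/2}+1).$$
For small $\alpha_1$ and large $A_1$, Theorem \ref{th-rate} gives exactly one eigenvalue in $\mathbb D_\alpha$, simple and unstable, when $k\ge1+\theta/2$. It gives none when $k\le1-\theta/2$.

For the remaining values we fix $\delta^3=1/(\alpha R_*)$, so that $\kappa=\delta^3k$, and we let $k$ range over the complex disc $|k-1|<\theta$. Now
$$\sigma\approx\alpha^{(2m+2)/3},\qquad M\alpha^2\lesssim\ell,\qquad\pi\alpha^2U''(\alpha)=-(1+o(1))\,\ell/\sqrt2 .$$
Define
$$s_*(k)=e^{i\pi/4}k^{1/2}-\frac i{\sqrt2},\qquad f(s,k)=\ell^{-1}\cD(b_0+\ell s,\delta^3k)-\big(s_*(k)-s\big).$$
Note that $|s_*|<2$. By \eqref{D} and continuity, there is $\varepsilon=o(1)$ such that
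\begin{equation}\label{upper}
|f(s,k)|\le\varepsilon(1+|s|)\qquad\text{whenever }\Im s\ge0\text{ and }(b_0+\ell s,\delta^3k)\in\Omega .
\end{equation}

We extend this smallness below the real axis. The function $f(\cdot,k)$ is holomorphic on $|s|\le S$, where $S=\theta\delta/(2\ell)\gtrsim\alpha^{-1/3}$. On this disc $|f|\le\alpha^{-C}$, by the first bound in Proposition \ref{prop-D}. On the lower half disc, $f(s,k)/(s-i)$ is holomorphic. It is bounded by $2\varepsilon$ on the diameter and by $\alpha^{-C}$ on the arc. Seen from a point with $|s|\le3$, the arc has harmonic measure $\omega\lesssim1/S$. The two-constants theorem gives
$$\Big|\frac{f(s,k)}{s-i}\Big|\le(2\varepsilon)^{1-\omega}\alpha^{-C\omega}=o(1).$$
Hence $f=o(1)$ uniformly for $|s|\le3$ and $|k-1|<\theta$.

By Rouch\'e's theorem, $\cD(b_0+\ell s,\delta^3k)$ has exactly one zero $s(k)$ in $|s|<3$. It is simple and holomorphic in $k$, and $s(k)=s_*(k)+o(1)$. By \eqref{upper} there is no other zero with $\Im s\ge0$. Cauchy's estimate gives $s'(k)=s_*'(k)+o(1)$ for $|k-1|\le\theta/2$.

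For real $k$ the corresponding eigenvalue is $c=b_0+\ell s(k)-i\alpha^3\ell^2k$. Therefore
$$\frac{\Im c}\ell=\frac{k^{1/2}-1}{\sqrt2}+o(1)\qquad\text{in }C^1\big([1-\tfrac\theta2,1+\tfrac\theta2]\big).$$
This function is strictly increasing and has a single zero $k_0=1+o(1)$. We set $R_{\mathrm{up}}=R_*/k_0$. The formula for the derivative follows from $R\partial_R=-k\partial_k$ and $\alpha\ell=R_*^{-1/2}$. \qed

\section{Profiles with a critical point}\label{sec-crit}

We now drop \eqref{norm} and assume only \eqref{decay}.

\begin{proposition}\label{prop-crit}
Suppose that $U'(z_0)=0$ and $U(z_0)\ne U_+$ for some $z_0\ge0$. Then there are $\alpha_n\to0$ for which \eqref{Ray} has a nonzero solution with $\Im c>0$.
\end{proposition}

Subtracting a constant, we take $U_+=0$ in the proof. For $\Im c>0$ put
$$q=\frac U{U-c},\qquad G(c)=\int_0^\infty\frac{U^2}{U-c}\,dz,\qquad\text{so that}\qquad G'(c)=\int_0^\infty q^2\,dz .$$
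The long wave dispersion relation will turn out to be $1+\alpha G'(c)=0$. We first find roots of this equation which survive perturbation.

\subsection{Choice of the wave numbers}

\begin{lemma}\label{lem-select}
There are $x_n\in\RR$, $0<y_n\to0$ and $0<\alpha_n\lesssim y_n^{3/2}$ with the following properties. For $c=x_n+y_ns$ and $t=\Im s>0$,
\begin{equation}\label{q2}
\alpha_n\|q\|^2\le4\max(t^{-1},t^{-2}).
\end{equation}
The functions $F_n(s)=1+\alpha_nG'(x_n+y_ns)$ vanish at $s=i$. They converge, locally uniformly on $\{\Im s>0\}$, to a holomorphic function $F\not\equiv0$.
\end{lemma}

\begin{proof}
Let $h(x,y)=\Im G(x+iy)=y\|q\|^2$. This is the Poisson integral of a finite positive measure with compact support. So $H(y)=\max_xh(x,y)$ exists and is nonincreasing. The function
$$yh(x,y)=\int_0^\infty\frac{y^2U^2}{(U-x)^2+y^2}\,dz$$
is nondecreasing in $y$, and hence so is $yH(y)$. In particular $H$ is locally Lipschitz.

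For small $y$ and $z\in[z_0,z_0+y^{1/2}]$, we have $|U(z)-U(z_0)|\lesssim y$ and $|U(z)|\gtrsim1$. Therefore
$$H(y)\ge h(U(z_0),y)\gtrsim y^{-1/2}.$$
Thus $y^{1/4}H(y)\to\infty$ as $y\to0$, and this function is not nondecreasing on any interval $(0,y_0)$. So there are points of differentiability $y_n\to0$ with
$$H'(y_n)<-\frac{H(y_n)}{4y_n}.$$
Let $x_n$ maximize $h(\cdot,y_n)$. At $(x_n,y_n)$ we have $\partial_xh=0$. We also have $\partial_yh=H'(y_n)$ there, because $H-h(x_n,\cdot)$ is minimal at $y_n$. By the Cauchy--Riemann equations,
$$G'(x_n+iy_n)=\partial_yh+i\partial_xh=H'(y_n)<0 .$$
Set $\alpha_n=-1/H'(y_n)$. Then $F_n(i)=0$ and $\alpha_n\le4y_n/H(y_n)\lesssim y_n^{3/2}$. Moreover
$$\alpha_n\|q\|^2\le\frac{4H(ty_n)}{tH(y_n)},$$
and the two monotonicity properties of $H$ give \eqref{q2}. Since $|F_n-1|\le\alpha_n\|q\|^2$, Montel's theorem provides a convergent subsequence. Its limit tends to $1$ as $t\to\infty$.
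\end{proof}

\subsection{Inviscid growing modes: proof of Proposition \ref{prop-crit}}

Let $\alpha=\alpha_n$ and $c=x_n+y_ns$ with $|s-i|\le\frac12$. All estimates below are uniform in $s$. Define
$$a=\frac{c^2}{(U-c)^2}-1=q^2-2q,\qquad\tilde a=\frac{(U-c)^2}{c^2}-1=\frac{U^2}{c^2}-\frac{2U}c .$$
We claim that, as $n\to\infty$,
\begin{equation}\label{claims}
\alpha\|q\|_{L^1}\to0,\qquad\alpha\|a\|_{L^1}\lesssim1,\qquad\alpha^2\|za\|_{L^1}\to0,\qquad\alpha\|\tilde a\|_{L^1}\to0 .
\end{equation}
The first claim follows from $\|q\|_{L^1}\lesssim1/y_n$, and the second from the first and \eqref{q2}. By \eqref{decay} there is $L_n\approx|\log y_n|$ such that $|q|\lesssim e^{-\eta_0z/2}$ for $z\ge L_n$. Hence $\alpha^2\|za\|_{L^1}\lesssim\alpha L_n\to0$.

For the last claim we need a lower bound on $|c|$. At $c_n=x_n+iy_n$ we have $|q|=|1+c_n/(U-c_n)|\le2|c_n|/y_n$, so
$$y_n^{-3/2}\lesssim\alpha_n^{-1}=|G'(c_n)|\le\|q\|^2\lesssim L_n|c_n|^2y_n^{-2}.$$
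Thus $|c_n|^2\gtrsim y_n^{1/2}/L_n$. The same bound holds for $c$, since $|c-c_n|\le y_n/2$. Therefore $\alpha\|\tilde a\|_{L^1}\lesssim\alpha(1+|c|^{-2})\lesssim y_nL_n\to0$.

Let $J=\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$. For $t\ge0$ we have $\|e^{-tJ}\|\le1$ and $\|e^{-tJ}-\mathrm{Id}\|\le2t$. Consider the Volterra equation
\begin{equation}\label{volt}
\begin{pmatrix}Z_1\\Z_2\end{pmatrix}(z)=\begin{pmatrix}1\\1\end{pmatrix}+\alpha\int_z^\infty e^{-\alpha(x-z)J}\begin{pmatrix}aZ_2\\\tilde aZ_1\end{pmatrix}(x)\,dx .
\end{equation}
Picard iteration gives a solution, holomorphic in $c$, with
$$|Z|\le\sqrt2\,\exp\big(\alpha\|a\|_{L^1}+\alpha\|\tilde a\|_{L^1}\big)\lesssim1 .$$
Differentiating \eqref{volt}, we find
$$(e^{-\alpha z}Z_1)'=-\alpha(1+a)e^{-\alpha z}Z_2,\qquad(e^{-\alpha z}Z_2)'=-\alpha(1+\tilde a)e^{-\alpha z}Z_1 .$$
So $\psi=e^{-\alpha z}Z_1$ solves $((U-c)^2\psi')'=\alpha^2(U-c)^2\psi$. This means that $\phi=(U-c)\psi$ solves the Rayleigh equation. It belongs to $H^2$, and it is nonzero because $Z_1\to1$ at infinity.

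By \eqref{claims}, dropping $\tilde a$ in \eqref{volt} and replacing the matrix exponential by the identity changes the right side by $o(1)$, uniformly in $z$. Hence $Z_2=1+o(1)$ uniformly, and then
$$Z_1(0)=1+\alpha\int_0^\infty a\,dz+o(1)=F_n(s)+o(1).$$
Thus $Z_1(0)$ converges to $F$ uniformly on $|s-i|\le\frac12$. As $F(i)=0$ and $F\not\equiv0$, Hurwitz's theorem shows that $Z_1(0)$ vanishes at some point of this disc for all large $n$. At that point $\phi(0)=0$ and $\Im c\ge y_n/2$. \qed

\subsection{Persistence at small viscosity}

The next fact is well known; see the discussion in \cite{GGN}. We include a proof which uses nothing about the shape of $U$.

\begin{lemma}\label{lem-visc}
Let $c_*$ be an unstable eigenvalue of \eqref{Ray} at $\alpha_*>0$. Then every neighborhood of $c_*$ contains an eigenvalue of \eqref{OS}, provided that $|\alpha-\alpha_*|$ and $1/R$ are small enough.
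\end{lemma}

\begin{proof}
For $\kappa\ge0$, $\alpha>0$ and $\Im c>0$, let
$$\mathcal B(\phi,\xi)=\int_0^\infty(U-c)(\phi'\bar\xi'+\alpha^2\phi\bar\xi)-i\kappa\int_0^\infty\Delta_\alpha\phi\,\Delta_\alpha\bar\xi .$$
We consider this form on $V=H^2_0$ if $\kappa>0$, and on $V=H^1_0$ if $\kappa=0$. It is coercive, since
$$-\Im\mathcal B(\phi,\phi)=\Im c\,(\|\phi'\|^2+\alpha^2\|\phi\|^2)+\kappa\|\Delta_\alpha\phi\|^2 .$$
Given $f\in L^2$, let $\phi\in V$ solve $\mathcal B(\phi,\xi)=\int f\bar\xi'$ for all $\xi\in V$, and put $T(\kappa,\alpha,c)f=U'\phi$. Multiplication by $U'$ is compact from $H^1$ to $L^2$. So $T$ is compact on $L^2$. It is also holomorphic in $c$, with norm $\cO(1/(\alpha\Im c))$. The weak form of \eqref{OS} with $\kappa=1/(\alpha R)$, or of \eqref{Ray} with $\kappa=0$, is $\mathcal B(\phi,\xi)=\int U'\phi\bar\xi'$. Hence $c$ is an eigenvalue exactly when $1-T$ is not invertible.

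The operator $T$ is norm continuous at points where $\kappa=0$. Indeed, let $(\kappa_j,\alpha_j,c_j)\to(0,\alpha,c)$ and $f_j\rightharpoonup f$. The corresponding $\phi_j$ are bounded in $H^1_0$. Testing against $C_c^\infty(0,\infty)$ shows that they converge weakly to the solution of the limit problem. So $T_jf_j\to Tf$ strongly. Since $T$ is compact, $(T_j-T)f_j\to0$, which implies $\|T_j-T\|\to0$.

By the analytic Fredholm theorem, $1-T(0,\alpha_*,\cdot)$ is invertible on the boundary of every sufficiently small disc centered at $c_*$. Suppose that such a disc contains no eigenvalue along a sequence $(\kappa_j,\alpha_j)\to(0,\alpha_*)$. For large $j$ the inverses $(1-T_j)^{-1}$ are uniformly bounded on its boundary, and hence at $c_*$ by the maximum principle. This is impossible, because $1-T(0,\alpha_*,c_*)$ has a nontrivial kernel.
\end{proof}

\subsection{Proof of Theorem \ref{th-all}}

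In case (i), Proposition \ref{prop-crit} gives the inviscid modes. Applying Lemma \ref{lem-visc} to any one of them gives the viscous statement.

In case (ii), $U'$ does not vanish on the nonempty, relatively open set $\{z\ge0:U(z)\ne U_+\}$. Suppose that a component of this set does not contain $0$. Then $U-U_+$ tends to zero at both of its ends, so $U$ has an extremum inside it, which is excluded. The set is therefore an interval $[0,z_*)$ with $z_*\le\infty$. The profile is strictly monotone on it and equals $U_+$ beyond it. In particular $U'(0)\ne0$ and $U(z)\ne U(0)$ for $0<z\le\infty$, so we may assume \eqref{norm}.

Take $\alpha=AR^{-1/4}$ with $A\ge A_0$ fixed. As $R\to\infty$,
$$R^{1/2}\cG\to2^{-1/2},\qquad R^{1/2}\cE\to A^{-2/3}.$$
Choose $A$ with $C_0A^{-2/3}\le\frac1{10}$. For all large $R$, Theorem \ref{th-rate} then gives an eigenvalue with $\alpha\Im c\ge\frac12R^{-1/2}$. Undoing the normalization changes only the constant. \qed

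\end{document}
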